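\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\newtheorem{df}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fP}{\mathfrak P}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}

\title[Jet determination in positive codimension]{Reflection identities and jet determination problems in positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

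\begin{document}

\begin{abstract}
We prove that real-analytic CR maps from a real-analytic generic submanifold of finite type into a real-analytic set without complex curves are determined by their jets of a locally fixed order. The dimensions and the maps are arbitrary, and the target need not be algebraic. The germs of these maps form a finite-dimensional subanalytic family. We also obtain finite jet determination for formal maps between smooth submanifolds of finite type in spaces of different dimensions.
\end{abstract}

\maketitle

\section{Introduction}

A CR map between two real submanifolds solves an overdetermined system, and a basic question is whether finitely many derivatives at one point suffice to recover it. The prototype is the theorem of Chern and Moser \cite{CM}: an equivalence between Levi nondegenerate hypersurfaces is determined by its $2$-jet.

For maps between submanifolds of the same dimension there is by now a large theory. See \cite{Za97,BER2,BMR,ELZ,Ju} for real-analytic submanifolds, \cite{KZ,LM07,KMZ} for smooth ones, and \cite{BDL,Tu,BeM} for finite smoothness. Blanc-Centi and Meylan \cite{BM} extended the Chern-Moser operator to generic submanifolds of finite type with a holomorphically nondegenerate model, and showed that $2$-jets suffice for Levi nondegenerate submanifolds of codimension two. In higher codimension the required order can be arbitrarily large \cite{GM}.

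\medskip

In this paper the source $M\subset\C^N$ is a generic submanifold of finite type in the sense of Kohn and Bloom-Graham, and the target $M'$ lies in a space $\C^{N'}$ of any dimension. The maps no longer form a group, and their degeneracies vary from one map to another. Finite jet determination is known for finitely nondegenerate maps \cite{La}, and for certain embeddings in codimension one or at generic points \cite{EL}. Results valid for all maps at all points began with Forstneri\v c's work on maps between spheres \cite{Fo}. For a real-analytic source of finite type, they were obtained by Mir and Zaitsev \cite{MZ} when $M'$ is a sphere, by Lamel and Mir \cite{LM22a} when $M'$ is a Nash manifold, and by Lamel, Mir and Rond \cite{LMR} when $M'$ is a Nash set. The survey \cite{LM22b} gives the history. All these last results use the algebraicity of the target. As far as we know, the problem has remained open without it, even for two strictly pseudoconvex real-analytic hypersurfaces. We solve it in general.

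\begin{theo}\label{analytic}
Let $M\subset\C^N$ be a real-analytic generic submanifold, of finite type at every point. Let $M'$ be a real-analytic subset of an open set in $\C^{N'}$ that contains no germ of a complex curve. For all compact sets $K\subset M$ and $K'\subset M'$ there is an integer $k$ with the following property. If $p\in K$ and $f,g\colon(M,p)\to M'$ are germs of real-analytic CR maps with $f(p)\in K'$ and $j^k_pf=j^k_pg$, then $f=g$. The same holds for formal maps.
\end{theo}

Targets that contain complex curves are treated in Corollary \ref{collapse}, and proper holomorphic maps in Corollary \ref{domains}. At a fixed pair of points, the submanifolds need not be analytic either.

\begin{theo}\label{smooth}
Let $M\subset\C^N$ be a smooth generic submanifold of finite type at $p$, and let $M'\subset\C^{N'}$ be a smooth submanifold of finite D'Angelo type at $p'$. There is an integer $k$ such that any two formal maps $(M,p)\to(M',p')$ with the same $k$-jet are equal. In particular, the $k$-jet determines every germ of a holomorphic map, and the Taylor series of every smooth CR map, from $(M,p)$ to $(M',p')$.
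\end{theo}

This appears to be new even when $M'$ is a sphere. In the real-analytic case we also describe the space of all maps.

\begin{theo}\label{param}
In Theorem \ref{analytic}, suppose that $K$ and $K'$ are subanalytic. Then the set $\mathcal J$ of all $\Lambda=(p,j^k_pf)$ with $p\in K$ and $f(p)\in K'$ is globally subanalytic. There are globally subanalytic maps $\varepsilon\colon\mathcal J\to(0,\infty)$ and $\Psi$ such that $\Psi(\Lambda,\cdot)$ is holomorphic on the ball of center $p$ and radius $\varepsilon(\Lambda)$, and has germ $f$ at $p$. For each $p\in K$, the germs at $p$ with $f(p)\in K'$ fall into finitely many homotopy classes.
\end{theo}

All three results come from one statement, in which nothing is assumed about the target. Call $f$ \emph{deformable} if it is the initial member of a nonconstant family of maps $M\to M'$ depending holomorphically on a complex parameter (Definition \ref{defo}). A deformable map is never determined by a finite jet. Once these maps are set aside, a single jet order works for all the others.

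\begin{theo}\label{main}
\begin{enumerate}
\item Let $M\subset\C^N$ be a real-analytic generic submanifold, of finite type at every point, and let $M'$ be any real-analytic subset of an open set in $\C^{N'}$. For all compact sets $K\subset M$ and $K'\subset M'$ there is $k$ such that two undeformable germs $f,g\colon(M,p)\to M'$ with $p\in K$, $f(p)\in K'$ and $j^k_pf=j^k_pg$ are equal.
\item Let $M$ be a formal generic submanifold of finite type at $0\in\C^N$, and let $M'$ be any formal real set at $0\in\C^{N'}$. There is $k$ such that two undeformable formal maps $(M,0)\to(M',0)$ with the same $k$-jet are equal.
\end{enumerate}
\end{theo}

We note two limits of these results. The proof does not give an explicit value of $k$. Also, for CR maps that are only $C^\infty$ we determine the Taylor series, whereas \cite{MZ,LM22a,LMR} determine the map itself when the target is algebraic. Under the hypotheses of Theorem \ref{smooth} no more can be expected (Example \ref{flat}).

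Several ideas in the proof come from earlier work. Reflecting twice through Segre varieties goes back to \cite{Fo,Za99}, and iterating identities along Segre sets to \cite{BER1,Za97}. Deformations are produced from a shortage of relations in \cite{MMZ,LM18}. The plan of finding equations common to all maps is that of \cite{MZ,LM22a,LMR}. Our new step is to obtain such equations without algebraicity. We study the ideal of analytic relations that hold for almost all maps, in the sense of an ultrafilter, and show that it either isolates the value of the map or yields a deformation. A multiplicity estimate over a Noetherian ring then takes the place of the degree bounds of the algebraic case.

\medskip

Section 2 introduces deformations, chains and rings of relations. In Section 3 we prove that finitely many reflection identities account for all undeformable maps (Theorem \ref{basic}). In Section 4 we bound the order of contact of two solutions and deduce Theorem \ref{main}. Section 5 contains the proofs of Theorems \ref{analytic}, \ref{smooth} and \ref{param}, and examples showing the role of the hypotheses.

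\section{Preliminaries}

We treat two settings together.
\begin{itemize}
\item[(A)] $M$ and $M'$ are real-analytic. A \emph{map} is a germ $f$, at some point $p\in M$, of a holomorphic map sending $M$ into $M'$. The point $p$ is part of the data. Since $M$ is generic, these are the germs of real-analytic CR maps.
\item[(F)] $M$ is a formal generic submanifold at $p=0$, and $M'$ is given by finitely many real formal series vanishing at $0$. A \emph{map} is a formal map with $f(0)=0$ sending $M$ into $M'$.
\end{itemize}
In (A), by compactness, it suffices to consider maps for which $p$ and $f(p)$ are close to given points, which we take as origins.

A bar over a power series conjugates its coefficients and its center. Let $d$ be the codimension of $M$ and $n=N-d$. In suitable linear coordinates $Z=(z,w)\in\C^n\times\C^d$, with conjugate variables $\zeta=(\chi,\tau)$, the complexification of $M$ is
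\[
\cM=\{(Z,\zeta): w=Q(z,\zeta)\}=\{(Z,\zeta):\tau=\bar Q(\chi,Z)\};
\]
see \cite{BER}. Write $M'=\{\rho(y,\bar y)=0\}$, where $\rho$ is a finite tuple with $\bar\rho(\eta,y)=\rho(y,\eta)$. Every map satisfies $\rho(f(Z),\bar f(\zeta))=0$ on the germ of $\cM$ at $(p,\bar p)$.

In (A) we fix small closed polydiscs $P\subset\C^N$ and $P'\subset\C^{N'}$ centered at $0$, such that these descriptions hold, with $Q,\bar Q,\rho$ holomorphic, near $P\times P$ and $P'\times P'$. We only consider maps with $p$ in the interior of $P$ and $f(p)$ in the interior of $P'$.

\begin{df}\label{defo}
A \emph{deformation} of a map $f$ is a power series $F(Z,t)$ centered at $(p,0)\in\C^N\times\C$, convergent in setting (A), such that $F(Z,0)=f(Z)$, $\partial F/\partial t\not\equiv0$, and
\begin{equation}\label{defeq}
\rho\big(F(Z,t),\bar F(\zeta,t')\big)=0\quad\text{on }\cM\times\C^2 .
\end{equation}
We call $f$ \emph{deformable} if it has a deformation, and \emph{undeformable} otherwise.
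\end{df}

\begin{rem}
Write $F=f+t^aF_a+\cdots$ with $a\ge1$ and $F_a\ne0$. For large $m$, the series $F(Z,(Z_1-p_1)^m)$ is a map different from $f$ with the same $(m-1)$-jet. So no finite jet determines a deformable map.

The coefficient of $t^a$ in \eqref{defeq} gives $\rho_y(f,\bar f)F_a=0$ on $\cM$. If $f$ is an equivalence, then $F_a\circ f^{-1}$ defines a nonzero holomorphic vector field tangent to $M'$. Hence equivalences of holomorphically nondegenerate submanifolds are undeformable, and Theorem \ref{main} contains the finite determination of these maps at points of finite type \cite{BMR,Ju}.
\end{rem}

\begin{df}
A \emph{chain} of length $\ell$ is a tuple $(x_0,\dots,x_\ell)$ of points $x_j=(z_j,w_j)\in\C^n\times\C^d$ such that $(x_i,x_j)\in\cM$ whenever $i$ is even and $|i-j|=1$. We denote by $\cC_\ell$ the germ at $(p,\bar p,p,\dots)$ of the manifold of chains, and by $\C[[\cC_\ell]]$ its ring of formal power series.
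\end{df}

For any $j$, the point $x_j$ and the $z_i$ with $i\neq j$ are coordinates on $\cC_\ell$. In particular, forgetting an end point of a chain is a submersion. The finite type assumption is used only through the following lemma.

\begin{lem}\label{segre}
Let $M$ be of finite type at $p$, let $\ell\ge d+2$ be even, and let $Y=\{x_\ell=p\}\subset\cC_\ell$. Then the map $(x_0,x_1)\colon Y\to\cM$ has generic rank $\dim\cM$.
\end{lem}

\begin{proof}
On $Y$, the point $x_1$ is a function of $z_1,\dots,z_{\ell-1}$. Up to conjugation, this function is the iterated Segre map of order $\ell-1$ at $p$. By the criterion of Baouendi, Ebenfelt and Rothschild, the iterated Segre maps of order at least $d+1$ of a real-analytic or formal generic submanifold of finite type have generic rank $N$ \cite{BER1,BER3}. Finally, $z_0$ is a free variable on $Y$, and $(z_0,x_1)$ are coordinates on $\cM$.
\end{proof}

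We now define the rings in which relations will be sought. Let $\mathcal O_\ell$ be the ring of functions of $(x_0,\dots,x_\ell,y_0,\dots,y_\ell)$ that are holomorphic near $P^{\ell+1}\times P'^{\,\ell+1}$ in (A), and the ring of formal series in these variables in (F). It is Noetherian; in (A) this is Frisch's theorem that the germs of holomorphic functions along a closed polydisc form a Noetherian ring \cite{Fr}. Put
\[
\cR_\ell=\mathcal O_\ell\big[\,y_{j,\alpha}: 0\le j\le\ell,\ \alpha\in\mathbb N^N,\ |\alpha|\ge1\,\big],
\]
where each $y_{j,\alpha}$ has $N'$ components, and write $y_{j,0}=y_j$. The \emph{differential order} of $H\in\cR_\ell$ is the largest $|\alpha|$ occurring in it.

\begin{df}
For a map $f$ and $H\in\cR_\ell$, we denote by $H[f]\in\C[[\cC_\ell]]$ the result of substituting $y_{j,\alpha}=\partial^\alpha f(x_j)$ for even $j$, and $y_{j,\alpha}=\partial^\alpha\bar f(x_j)$ for odd $j$.

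We let $\cA\subset\cR_2$ be the subring of elements that involve no $y_{2,\alpha}$ with $|\alpha|\ge1$. We let $\cB\subset\cA$ be the subring of elements that, in addition, involve neither $x_0$ nor any $y_{0,\alpha}$, $|\alpha|\ge0$.
\end{df}

In each of these rings, the elements of differential order at most $k$ form a Noetherian subring. We need two operations.

\emph{Shifts.} For $H\in\cR_2$ and $2\le j\le\ell$, let $H^{(j)}\in\cR_\ell$ be obtained by adding $j-2$ to the index of each point of the chain and of its jet variables, and by conjugating the coefficients if $j$ is odd. For $H\in\cB$ this also makes sense with $j=1$. We have $H^{(j)}[f]=0$ if and only if $H[f]=0$.

\emph{Total derivatives.} Use $(z_0,z_1,x_2)$ as coordinates on $\cC_2$, so that $w_1=\bar Q(z_1,x_2)$ and $w_0=Q(z_0,x_1)$. Each coordinate vector field has the form $X=\sum a_{j,i}\,\partial/\partial x_{j,i}$, where the $a_{j,i}$ are polynomials in the first derivatives of $Q$ and $\bar Q$. The derivation
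\[
T=X+\sum_{j,i,\alpha}a_{j,i}\;y_{j,\alpha+e_i}\cdot\frac{\partial}{\partial y_{j,\alpha}}
\]
of $\cR_2$ satisfies $(TH)[f]=X(H[f])$ and raises the differential order by at most one. If $X$ is a component of $\partial/\partial z_0$ or $\partial/\partial z_1$, then all $a_{2,i}$ vanish, and $T$ preserves both $\cA$ and $\cB$.

\section{The basic identities}

In this section $M$ need not be of finite type.

\begin{df}
A map $f$ satisfies $G\in\cA^{N'}$ \emph{regularly} if
\[
G[f]=0\qquad\text{and}\qquad\Big(\det\frac{\partial G}{\partial y_2}\Big)[f]\neq0 .
\]
\end{df}

The second condition only says that a power series is not identically zero. Thus, on a generic chain, $f(x_2)$ is an isolated solution of equations whose coefficients are given by jets at $x_0$ and $x_1$.

\begin{theo}\label{basic}
There is a finite set $\mathcal G\subset\cA^{N'}$ such that every undeformable map satisfies some $G\in\mathcal G$ regularly.
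\end{theo}

Fix an ultrafilter on a nonempty set of maps. A property holds for \emph{almost all} $f$ if the set of maps having it belongs to the ultrafilter. Consider the ideal
\[
\fP=\{H\in\cA: H[f]=0\text{ for almost all }f\}.
\]
If $H\notin\fP$, then $H[f]\ne0$ for almost all $f$. By Noetherianity, the part of $\fP$ of differential order at most $k$ is finitely generated. Therefore:
\begin{equation}\label{simul}
\parbox{0.85\textwidth}{for each $k$, almost all $f$ satisfy $H[f]=0$ simultaneously for all $H\in\fP$ of differential order at most $k$.}
\end{equation}

Given $f$, let $\F$ be the fraction field of $\C[[\cC_2]]$. Let $\F_j\subset\F$ be the fraction field of the ring of power series in $x_j$ alone. An element of $\F$ killed by $\partial/\partial z_0$ and $\partial/\partial z_1$ lies in $\F_2$, as one sees by expanding it in iterated Laurent series over $\F_2$. For $H\in\cA$, let $H[f](v)\in\C[[\cC_2]][[v]]$ be defined like $H[f]$, but with $y_2=f(x_2)+v$.

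Let $\cS$ be one of the rings $\cA$, $\cB$. Let $r=r_\cS\ge0$ be the largest integer for which there is $G=(G_1,\dots,G_r)$, with entries in $\fP\cap\cS$, such that some $r\times r$ minor $\Delta$ of $\partial G/\partial y_2$ does not belong to $\fP$. If $r=0$, then $\Delta=1$. Fix such $G$ and $\Delta$, and split $y_2=(y',y'')$ and $v=(v',v'')$ so that $\Delta=\det\partial G/\partial y'$.

For almost all $f$ we have $G[f]=0$ and $\Delta[f]\neq0$. The implicit function theorem over $\F$ then gives a unique
\[
V(v'')=(\varphi(v''),v'')\in\F[[v'']]^{N'}\quad\text{with}\quad V(0)=0,\quad G[f](V)=0 .
\]
For $1\le i\le N'-r$ define
\[
D_iH=\det\frac{\partial(G_1,\dots,G_r,H)}{\partial(y',y''_i)} .
\]
Since $\partial\varphi/\partial v''=-(G_{y'}^{-1}G_{y''})[f](V)$, the chain rule gives
\begin{equation}\label{chain}
(D_iH)[f](V)=\Delta[f](V)\,\frac{\partial}{\partial v''_i}\big(H[f](V)\big),
\end{equation}
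and $\Delta[f](V)$ is a unit of $\F[[v'']]$. We shall twice use the following observation.

\begin{lem}\label{zero}
Let $R$ be a commutative $\mathbb Q$-algebra and $u$ a unit of $R[[a_1,\dots,a_q]]$. If a set of series without constant term is stable under the operators $u\,\partial/\partial a_i$, then all its elements are zero.
\end{lem}

\begin{proof}
A nonzero element of least order would be sent by one of these operators to a nonzero element of smaller order.
\end{proof}

\begin{lem}\label{fibre}
Let $k$ be an integer. For almost all $f$:
\begin{itemize}
\item[(a)] $H[f](V)=0$ for all $H\in\fP\cap\cS$ of differential order at most $k$;
\item[(b)] the coefficients of $V$ lie in $\F_2$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $k$ exceeds the differential order of $G$. By the maximality of $r$, each $D_i$ maps $\fP\cap\cS$ into itself, and it preserves the elements of differential order at most $k$. By \eqref{chain}, the set of series $H[f](V)$ in (a) is stable under the operators $\Delta[f](V)\,\partial/\partial v''_i$. By \eqref{simul}, their constant terms $H[f]$ all vanish, for almost all $f$. Now (a) follows from Lemma \ref{zero}.

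Let $X$ be a component of $\partial/\partial z_0$ or $\partial/\partial z_1$, acting on coefficients, and let $T$ be its total derivative. Since $X$ kills $f(x_2)$, we have $X(G[f](v))=(TG)[f](v)$. Applying $X$ to $G[f](V)=0$ gives
\[
(TG)[f](V)+G_{y'}[f](V)\,X\varphi=0 .
\]
The entries of $TG$ lie in $\fP\cap\cS$, so the first term vanishes by (a). The matrix $G_{y'}[f](V)$ is invertible, hence $X\varphi=0$. This proves (b).
\end{proof}

We write $A(x_2,a)$ for the series $V$ obtained from $\cS=\cA$, and $B(x_2,b)$ for the one obtained from $\cS=\cB$. Here $a$ and $b$ are the respective free variables $v''$. The corresponding systems are denoted by $G^\cA$ and $G^\cB$. Informally, $f+B$ describes the values at $x_2$ that are compatible with the jets at $x_1$, and $f+A$ those compatible with the jets at both $x_0$ and $x_1$. By Lemma \ref{fibre}(b), the conjugate series $\bar A(x_1,a')$ and $\bar B(x_1,b')$ are defined, with coefficients in $\F_1$.

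\begin{prop}\label{orth}
For almost all $f$,
\begin{equation}\label{AA}
\rho\big(f(x_2)+A(x_2,a),\ \bar f(x_1)+\bar A(x_1,a')\big)=0\quad\text{in }\F[[a,a']].
\end{equation}
\end{prop}

\begin{proof}
Each of the finitely many assertions below holds for almost all $f$.

\emph{Step 1.} The components of $\rho(y_2,y_1)$ belong to $\fP\cap\cB$. Lemma \ref{fibre}(a) gives $\rho(f(x_2)+B(x_2,b),\bar f(x_1))=0$. This is an identity in $(x_2,x_1)\in\cM$. Conjugating it and using the reality of $\rho$ and $\cM$, we obtain
\begin{equation}\label{fB}
\rho\big(f(x_2),\ \bar f(x_1)+\bar B(x_1,b')\big)=0 .
\end{equation}

\emph{Step 2.} For $H\in\cA$ and $W\in\F[[a]]^{N'}$ without constant term, define $H\langle W\rangle\in\F[[a,b']]$ like $H[f]$, except that
\[
y_1=\bar f(x_1)+\bar B(x_1,b'),\qquad y_2=f(x_2)+W(a).
\]
The variables $y_{1,\alpha}$ with $|\alpha|\ge1$ keep their usual values. Conjugate the identity $G^\cB[f](B)=0$ and apply it to the pair $(x_0,x_1)\in\cM$. Since $\bar B$ depends only on $x_1$, this gives $(G^\cB)^{(1)}\langle W\rangle=0$.

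Let $\bar D_i$ be the operators on $\cA$ formed from $(G^\cB)^{(1)}$ and the variable $y_1$, in the same way as the $D_i$ were formed from $G^\cB$ and $y_2$. The computation that gave \eqref{chain} now gives
\begin{equation}\label{chain2}
(\bar D_iH)\langle W\rangle=u\,\frac{\partial}{\partial b'_i}\,H\langle W\rangle\qquad(H\in\cA),
\end{equation}
where $u$ is a unit of $\F[[b']]$.

Let $\mathcal H\subset\cA$ be the smallest set that contains the components of $\rho(y_2,y_1)$ and is stable under the $\bar D_i$. The differential order of its elements is at most that of $G^\cB$. By \eqref{fB} and \eqref{chain2}, we have $H\langle0\rangle=0$ for every $H\in\mathcal H$. Setting $b'=0$ shows that $\mathcal H\subset\fP$.

Now apply Lemma \ref{fibre}(a) with $\cS=\cA$. It gives $H[f](A)=0$ for all $H\in\mathcal H$ at once; that is, all the series $H\langle A\rangle$ vanish at $b'=0$. By \eqref{chain2} and Lemma \ref{zero}, with $R=\F[[a]]$, they vanish identically. In particular,
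\begin{equation}\label{AB}
\rho\big(f(x_2)+A(x_2,a),\ \bar f(x_1)+\bar B(x_1,b')\big)=0 .
\end{equation}

\emph{Step 3.} The entries of $G^\cB$ belong to $\fP\cap\cA$, so $G^\cB[f](A)=0$ by Lemma \ref{fibre}(a). Uniqueness in the implicit function theorem gives $A(x_2,a)=B(x_2,\beta(x_2,a))$, where $\beta$ consists of some of the components of $A$. Substituting $b'=\bar\beta(x_1,a')$ in \eqref{AB} yields \eqref{AA}.
\end{proof}

\begin{prop}\label{deform}
If $r_\cA<N'$, then almost all $f$ are deformable.
\end{prop}

\begin{proof}
We have to remove the denominators from \eqref{AA}. Take $G=G^\cA$, with its minor $\Delta$, and put $\Delta_f=\Delta[f]$. Let $e_1$ be the first basis vector in the space of the variables $a=v''$, and write
\[
A(x_2,te_1)=\sum_{j\ge1}A_j(x_2)\,t^j,\qquad A_j\in\F_2^{N'} .
\]
One component of $A_1$ equals $1$.

Expand $G[f](v)=L'v'+L''v''+O(|v|^2)$, so that $\det L'=\Delta_f$. Substitute $v'=\Delta_f\,\xi$ and $v''=\Delta_f^2\,te_1$, and multiply by the adjugate matrix $\adj L'$. The result is $\Delta_f^2$ times
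\[
\xi+t\,(\adj L')L''e_1+\Theta(\xi,t),
\]
where $\Theta$ is a power series on $\cC_2\times\C^r\times\C$ of order at least two in $(\xi,t)$, convergent in setting (A). By the ordinary implicit function theorem, this expression has a zero $\xi$ which is a power series on $\cC_2\times\C$, vanishes for $t=0$, and converges in setting (A). By uniqueness over $\F$,
\begin{equation}\label{cleared}
\sum_{j\ge1}\Delta_f^{2j}A_j\,t^j=(\Delta_f\,\xi,\ \Delta_f^2\,te_1).
\end{equation}

Expand $\Delta_f$ in powers of the coordinates $(z_0,z_1)$, centered at the base point. Let $\gamma$ be the lexicographically least exponent with a nonzero coefficient, and let $\delta(x_2)$ be this coefficient. Since $A_j$ depends only on $x_2$, the coefficient with exponent $2j\gamma$ in $\Delta_f^{2j}A_j$ is $\delta^{2j}A_j$. By \eqref{cleared}, $\delta^{2j}A_j$ is therefore a power series. So is
\[
F(Z,t)=f(Z)+\sum_{j\ge1}\delta(Z)^{2j}A_j(Z)\,t^j .
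\]
In setting (A), the Cauchy estimates for \eqref{cleared} show that $F$ converges. We have $\partial_tF(Z,0)=\delta^2A_1\ne0$. Finally, \eqref{defeq} follows from \eqref{AA} on putting $a=\delta(x_2)^2te_1$ and $a'=\bar\delta(x_1)^2t'e_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basic}]
For $G\in\cA^{N'}$, let $I_G$ be the set of undeformable maps that do not satisfy $G$ regularly. If the theorem fails, every finite intersection of the sets $I_G$ is nonempty. There is then an ultrafilter on the set of undeformable maps that contains all the $I_G$. For this ultrafilter, Proposition \ref{deform} forces $r_\cA=N'$. Hence almost all $f$ satisfy $G^\cA$ regularly, which is impossible since $I_{G^\cA}$ belongs to the ultrafilter.
\end{proof}

\section{The order of contact of two maps}

From now on $M$ is of finite type, and $\ell\ge d+2$ is a fixed even integer. We first propagate a basic identity along a chain of length $\ell$.

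Let $G\in\cA^{N'}$ have differential order $s$. We divide the relevant variables of $\cR_\ell$ into three groups:
\begin{align*}
\pi&=\big(x_0,\ x_1,\ (y_{0,\alpha},y_{1,\alpha})_{|\alpha|\le(\ell-1)s}\big),\\
\mathbf z&=(z_2,\dots,z_\ell),\\
u&=\big(w_j,\ (y_{j,\alpha})_{|\alpha|\le(\ell-j)s}\big)_{2\le j\le\ell}.
\end{align*}

\begin{lem}\label{system}
There is a system $\Sigma(\pi,\mathbf z,u)$ of elements of $\cR_\ell$, with as many entries as $u$, such that every map $f$ satisfying $G$ regularly has $\Sigma[f]=0$ and $(\det\partial\Sigma/\partial u)[f]\ne0$.
\end{lem}

\begin{proof}
Let $T_1,\dots,T_N$ be the total derivatives of the components of $\partial/\partial x_2$, and put $T^\alpha=T_1^{\alpha_1}\cdots T_N^{\alpha_N}$. By induction, for $\alpha\ne0$,
\[
T^\alpha G=\frac{\partial G}{\partial y_2}\,y_{2,\alpha}+\cdots,
\]
where the dots involve $y_{2,\beta}$ only for $|\beta|<|\alpha|$, and $y_{0,\beta}$, $y_{1,\beta}$ only for $|\beta|\le s+|\alpha|$. Let $\Sigma$ consist, for $2\le j\le\ell$, of
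\[
w_j-Q(z_j,x_{j-1})\qquad\text{and}\qquad(T^\alpha G)^{(j)},\quad|\alpha|\le(\ell-j)s,
\]
with $\bar Q$ in place of $Q$ when $j$ is odd. These expressions involve only $\pi,\mathbf z,u$, and they vanish along $f$. Order the unknowns by increasing $j$; for each $j$, put $w_j$ first and then the $y_{j,\alpha}$ by increasing $|\alpha|$. The matrix $\partial\Sigma/\partial u$ is then block triangular. Its diagonal blocks are identity matrices and shifts of $\partial G/\partial y_2$, whose determinants do not vanish along $f$.
\end{proof}

The determinant in Lemma \ref{system} may vanish at the base point, to an order that depends on $f$. The next lemma gives a bound that does not involve this order. It is in the spirit of the multiplicity estimates of \cite{Ga}.

\begin{lem}\label{mult}
Let $R$ be a Noetherian ring, let $\Sigma_1,\dots,\Sigma_m,H\in S=R[[\sigma,v_1,\dots,v_m]]$, and put $J=\det\partial\Sigma/\partial v$. There is an integer $\mu$ with the following property. Let $\theta$ be a homomorphism from $R$ to a field $\kappa$, applied to coefficients, and let $v(\sigma)\in(\sigma\kappa[[\sigma]])^m$ satisfy
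\[
\Sigma^\theta(\sigma,v(\sigma))=0,\qquad(JH)^\theta(\sigma,v(\sigma))\ne0 .
\]
Then $H^\theta(\sigma,v(\sigma))$ has order at most $\mu$.
\end{lem}

\begin{proof}
By Noetherian induction, we may assume that $R\neq0$ and that the assertion holds for the images of the data over every proper quotient of $R$. If $ab=0$ with $a,b\ne0$ in $R$, then each $\theta$ factors through $R/(a)$ or $R/(b)$, and we are done. So let $R$ be a domain.

The ring $S$ is Noetherian and $\mathfrak m=(\sigma,v_1,\dots,v_m)$ is prime. It has $m+1$ generators, and the chain $0\subset(\sigma)\subset(\sigma,v_1)\subset\cdots$ shows that its height is $m+1$. Thus $S_{\mathfrak m}$ is a regular local ring. Put
\[
\mathfrak a=\{a\in S:(JH)^\nu a\in(\Sigma_1,\dots,\Sigma_m)\text{ for some }\nu\}.
\]
Let $\mathfrak q\subset\mathfrak m$ be a minimal prime of $\mathfrak a$. It contains the $\Sigma_i$. It contains neither $J$ nor $H$, because $JH$ is not a zero divisor modulo $\mathfrak a$. The derivations $\partial/\partial v_i$ induce linear forms on $\mathfrak qS_{\mathfrak q}/\mathfrak q^2S_{\mathfrak q}$. As $J\notin\mathfrak q$, the classes of $\Sigma_1,\dots,\Sigma_m$ in this space are linearly independent. The ring $S_{\mathfrak q}$ is a localization of $S_{\mathfrak m}$, hence regular, so $\mathfrak q$ has height at least $m$.

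A prime contained in $\mathfrak m$ and containing $\mathfrak a+(H)$ strictly contains such a $\mathfrak q$, and therefore equals $\mathfrak m$. Consequently some power $\sigma^{\mu_0}$ lies in $(\mathfrak a+(H))S_{\mathfrak m}$. In other words,
\begin{equation}\label{null}
c\,\sigma^{\mu_0}=a+bH,\qquad a\in\mathfrak a,\quad b,c\in S,
\end{equation}
where the constant term $c_0\in R$ of $c$ is not zero.

Apply $\theta$ to \eqref{null} and substitute $v(\sigma)$. The image of $a$ vanishes, since that of $\Sigma$ does and that of $JH$ does not. If $\theta(c_0)\ne0$, the image of $c$ is a unit, so the image of $H$ has order at most $\mu_0$. The remaining $\theta$ factor through $R/(c_0)$, and the induction hypothesis applies to them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $G,\tilde G$ in the finite set $\mathcal G$ of Theorem \ref{basic}, and an index $1\le i\le N'$. It suffices to bound the order at $p$ of $f_i-g_i$, where $f$ and $g$ satisfy $G$ and $\tilde G$ regularly and $f_i\ne g_i$.

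Introduce a second set of variables $\tilde y_{j,\alpha}$, to be evaluated along $g$. Combine the systems of Lemma \ref{system} for $G$ and $\tilde G$, listing the equations for the $w_j$ only once. Keep the names $\pi,\mathbf z,u,\Sigma$ for the combined data. The system is again square and block triangular. With $J=\det\partial\Sigma/\partial u$ and $H=(y_\ell-\tilde y_\ell)_i$, we have
\[
\Sigma[f,g]=0,\qquad (JH)[f,g]\ne0\qquad\text{in }\C[[\cC_\ell]].
\]

Let $R$ be the ring of functions of $\pi,\mathbf z,u$, defined like $\cR_\ell$ but with both sets of variables, and with further polynomial variables $e\in\C^{n(\ell-1)}$. It has finitely many variables, so it is Noetherian. For $\Phi(\pi,\mathbf z,u)\in R$, let $\widehat\Phi\in R[[\sigma,v]]$ be the formal Taylor expansion of $\Phi(\pi,\mathbf z+\sigma e,u+v)$. Note that $\widehat J=\det\partial\widehat\Sigma/\partial v$. Let $\mu$ be the integer given by Lemma \ref{mult} for $\widehat\Sigma$ and $\widehat H$. It does not depend on $f$, $g$ or $p$.

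Let $Y$ be as in Lemma \ref{segre}. For $c\in Y$ and $h\in\C^{n(\ell-1)}$, denote by $c+h$ the chain with the same $x_0,x_1$ as $c$ and with $\mathbf z$ replaced by $\mathbf z+h$. By Lemma \ref{segre}, the map $(c,h)\mapsto c+h$ has generic rank $\dim\cC_\ell$. Composition with such a map is injective on power series, so $(JH)[f,g](c+h)\ne0$ in $\C[[Y]][[h]]$. Considering the lowest homogeneous part in $h$, we find a vector $e^0\in\C^{n(\ell-1)}$ such that
\begin{equation}\label{nonzero}
(JH)[f,g](c+\sigma e^0)\neq0\quad\text{in }\C[[Y]][[\sigma]].
\end{equation}

Let $\kappa$ be the fraction field of $\C[[Y]]$. Define $\theta\colon R\to\kappa$ by evaluating along $(f,g)$, restricting to $Y$, and setting $e=e^0$. Put
\[
v(\sigma)=u[f,g](c+\sigma e^0)-u[f,g](c).
\]
Taylor's formula gives $\widehat\Phi^\theta(\sigma,v(\sigma))=\Phi[f,g](c+\sigma e^0)$. By \eqref{nonzero} and Lemma \ref{mult}, the series
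\[
(f_i-g_i)\big(x_\ell(c+\sigma e^0)\big)
\]
has order at most $\mu$ in $\sigma$. But $x_\ell(c+\sigma e^0)-p$ is divisible by $\sigma$, since $x_\ell=p$ on $Y$. Hence $f_i-g_i$ has order at most $\mu$ at $p$.
\end{proof}

\section{The case of a target of finite type}

We first show that a deformation forces the target to contain curves. Statements of this kind appear in \cite{MMZ,LM18}; we include a proof that covers the formal setting. In setting (A), let $\mathcal E\subset M'$ be the set of points through which there passes a complex curve contained in $M'$. This set is closed in $M'$ \cite{Le,DA}.

\begin{prop}\label{curves}
Let $f$ be deformable. In setting {\rm(A)}, $f$ sends a neighborhood of $p$ in $M$ into $\mathcal E$. In setting {\rm(F)}, there is a nonzero formal curve $\gamma$ with $\gamma(0)=0$ and $\rho(\gamma(t),\bar\gamma(t'))=0$.
\end{prop}

\begin{proof}
Let $F$ be a deformation of $f$. In (A), since $M$ is generic, $t\mapsto F(q,t)$ is nonconstant for a dense set of $q\in M$ near $p$. For these $q$ we have $f(q)\in\mathcal E$, and $\mathcal E$ is closed.

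In (F), the formal parametrization of $M$ by $\R^{2n+d}$ has complex rank $N$. Restricting it to a generic real line, we obtain an arc $Z(\sigma)$ with $(Z(\sigma),\bar Z(\sigma))\in\cM$ such that $\Phi(\sigma,t)=F(Z(\sigma),t)$ depends on $t$. We have $\rho(\Phi(\sigma,t),\bar\Phi(\sigma,t'))=0$.

Let $I_m$ be the kernel and $E_m$ the image of the homomorphism
\[
\C[[\sigma,y]]\to\C[[\sigma]][t]/(t^m),\qquad y\mapsto\Phi .
\]
Then $E_m$ is a free $\C[[\sigma]]$-module of finite rank. Some component of $\Phi(\sigma,t)-\Phi(\sigma,0)$ has finite order $a$ in $t$, and its powers show that this rank is at least $m/a$. Since all the modules involved are free, the map
\[
\C[[\sigma,y,\eta]]/(I_m,\bar I_m)=E_m\otimes_{\C[[\sigma]]}\bar E_m\longrightarrow\C[[\sigma]][t,t']/(t^m,t'^{\,m})
\]
is injective; here $\bar I_m$ is taken in the variables $(\sigma,\eta)$. Hence the components of $\rho$ lie in $(I_m,\bar I_m)$.

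Setting $\sigma=0$ in $I_m$ gives a decreasing sequence of ideals $\mathfrak b_m\subset\C[[y]]$. Their codimensions are the ranks of the $E_m$, and the components of $\rho$ lie in $(\mathfrak b_m,\bar{\mathfrak b}_m)$. The ideal $\mathfrak b=\bigcap\mathfrak b_m$ thus has infinite codimension. By Chevalley's lemma, for each $\nu$ we have $\mathfrak b_m\subset\mathfrak b+(y)^\nu$ for large $m$. By Krull's intersection theorem, the components of $\rho$ lie in $(\mathfrak b,\bar{\mathfrak b})$. Choose a prime containing $\mathfrak b$ whose quotient ring has dimension one. The normalization of this ring is $\C[[t]]$, and the image of $y$ in it is the required curve.
\end{proof}

Theorem \ref{main}(1) and Proposition \ref{curves} give the following statement. For Nash targets it is due to Lamel, Mir and Rond \cite{LMR}.

\begin{coro}\label{collapse}
Let $M,M',K,K'$ be as in Theorem \ref{main}{\rm(1)}. There is $k$ such that two germs $f,g\colon(M,p)\to M'$ with $p\in K$, $f(p)\in K'$ and $j^k_pf=j^k_pg$ are equal, provided that neither sends a neighborhood of $p$ in $M$ into $\mathcal E$.
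\end{coro}

\begin{proof}[Proof of Theorem \ref{analytic}]
Apply Corollary \ref{collapse} with $\mathcal E=\emptyset$. The last assertion follows because every formal map from a real-analytic generic submanifold of finite type into a real-analytic set without complex curves is convergent, by a theorem of Lamel and Mir \cite{LM18}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Replace the defining functions of $M$ and $M'$ by their Taylor series. Finite D'Angelo type means that $\operatorname{ord}\rho(\gamma,\bar\gamma)/\operatorname{ord}\gamma$ is bounded over all nonconstant germs of holomorphic curves $\gamma$ through $p'=0$. The truncations of a formal curve as in Proposition \ref{curves} would violate this bound. So all formal maps are undeformable, and Theorem \ref{main}(2) applies. The Taylor series of a smooth CR map is given by a formal map \cite[\S1.7]{BER}.
\end{proof}

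\begin{coro}\label{domains}
Let $\Omega\subset\C^N$, $N\ge2$, and $\Omega'\subset\C^{N'}$ be bounded domains with smooth real-analytic boundaries. There is $k$ such that two proper holomorphic maps $\Omega\to\Omega'$ are equal as soon as they extend holomorphically across some $p\in\partial\Omega$ and have the same $k$-jet there.
\end{coro}

\begin{proof}
A compact real-analytic subset of a complex Euclidean space contains no complex curve \cite{DF}. In particular $\partial\Omega$ is of finite type. Apply Theorem \ref{analytic} with $K=\partial\Omega$ and $K'=\partial\Omega'$.
\end{proof}

For the next proof, \emph{definable} means globally subanalytic. We use the standard facts that these sets form an o-minimal structure, with decomposition into analytic cells and definable choice \cite{vdD,vdDM}. A homotopy is a continuous path of maps, holomorphic on a common neighborhood of $p$, that send $M$ into $M'$ and $p$ into $K'$.

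\begin{proof}[Proof of Theorem \ref{param}]
We may work with one pair of polydiscs $P,P'$, since finitely many suffice. All maps are undeformable. We first treat the maps that satisfy a given $G\in\mathcal G$ regularly.

\emph{Step 1: the graphs lie in a definable family of sets of dimension at most $2N$.} Let $\Sigma$ be the system of Lemma \ref{system}, and let $J=\det\partial\Sigma/\partial u$. Let $\mathcal W$ be the set of $(\pi,\mathbf z,u)$ with $\Sigma=0$ and $J\ne0$, all $x_j$ and $y_j$ being interior to $P$ and $P'$. It is definable, and its fibers over $(\pi,\mathbf z)$ are discrete, hence finite. For $\lambda=(\pi,L)$, where $L\colon\C^N\to\C^{n(\ell-1)}$ is complex affine, let $\Gamma_\lambda$ be the closure of
\[
\{(x_\ell,y_\ell):(\pi,L(\xi),u)\in\mathcal W\text{ for some }\xi\in\C^N\text{ and some }u\}.
\]
The sets $\Gamma_\lambda$ form a definable family, and their real dimension is at most $2N$.

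Let $f$ satisfy $G$ regularly. Take a small polydisc in $\cC_\ell$, in the coordinates $(x_0,z_1,\mathbf z)$, on which $J[f]$ is holomorphic. The pairs $(x_0,x_1)$ for which $J[f]$ vanishes for all $\mathbf z$ form a nowhere dense set. By Lemma \ref{segre}, there is $c\in Y$ in this polydisc at which $(x_0,x_1)\colon Y\to\cM$ is a submersion, and whose image is outside that set.

Since $Y$ is a fiber of the submersion $x_\ell$, the map $(x_0,x_1,x_\ell)\colon\cC_\ell\to\cM\times\C^N$ is a submersion at $c$. Freeze $(x_0,x_1)$ at their values at $c$. Then $\mathbf z\mapsto x_\ell$ is a submersion at $\mathbf z(c)$, and $J[f]$ is not identically zero near this point. For a generic $L$ with $L(0)=\mathbf z(c)$, the map $x_\ell\circ L$ is a local biholomorphism $(\C^N,0)\to(\C^N,p)$ and $J[f]\circ L\not\equiv0$. Take $\pi=\pi[f](c)$. Then $\Gamma_\lambda$ contains the graph of $f$ over a dense subset of a small ball $B(p,\varepsilon)$, hence over the whole ball.

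\emph{Step 2: the graphs themselves belong to a definable family.} Choose an analytic cell decomposition of the space of $(\lambda,p,\varepsilon,Z,y)$, in this order, compatible with the set
\[
\{(Z,y)\in\Gamma_\lambda,\ |Z-p|<\varepsilon\}.
\]
For fixed $(\lambda,p,\varepsilon)$, it divides $\Gamma_\lambda\cap(B(p,\varepsilon)\times\C^{N'})$ into connected analytic manifolds of dimension at most $2N$. Let $f$ be as in Step 1. Each of these manifolds either lies in the graph of $f$ or meets it in a proper analytic subset. In the second case, the intersection projects to a null set in the ball. The graph is therefore the closure, over the ball, of the union of those manifolds that it contains.

There are finitely many subsets of the set of cells, and finitely many $G$. We thus obtain one definable family of sets that includes the graph of every map over some ball about its base point.

\emph{Step 3.} Retain only the parameters for which $p\in K$, the ball lies in $P$, and the set is the graph of a holomorphic map from the ball into the interior of $P'$ that sends $M$ into $M'$ and $p$ into $K'$. These conditions are definable, and the resulting germs are exactly those under consideration. The pair $(p,j^k_pf)$ is a definable function of the parameter, so its image $\mathcal J$ is definable. A definable section of this function gives $\varepsilon$ and $\Psi$. By Theorem \ref{analytic}, $\Psi(\Lambda,\cdot)$ represents the only germ with jet $\Lambda$.

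Finally, fix $p$. A bounded definable family of continuous maps is jointly continuous over each piece of a finite definable partition of the parameter set \cite[Chapter 6, \S2]{vdD}. So the part of $\mathcal J$ over $p$ is a finite union of cells over which $\varepsilon$ and $\Psi$ are continuous. Cells are path connected, and $\varepsilon$ has a positive minimum along a path. Each cell thus lies in a single homotopy class.
\end{proof}

We end with three examples. In each of them the target is a strictly pseudoconvex real-analytic hypersurface.

\begin{exa}
The integer $k$ cannot be bounded in terms of the dimensions. For $m\ge2$, the maps $(z,w)\mapsto(z,\pm z^m,w)$ send $\{\im w=|z|^2+|z|^{2m}\}$ into $\{\im w=|z_1|^2+|z_2|^2\}$, and have the same $(m-1)$-jet at $0$.
\end{exa}

\begin{exa}
In Theorem \ref{analytic} it is not enough that $M$ be connected and of finite type on a dense open set. Near $0\in\C^3$, consider
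\begin{align*}
M&=\{\im w_1=|z|^2,\ \ w_2=\bar w_2\,e^{i|z|^4}\},\\
M'&=\{\im w_1=|z|^2+|w_2-\bar w_2\,e^{i|z|^4}|^2\}.
\end{align*}
The set $M$ is a generic submanifold of codimension two contained in $M'$. Where $w_2\neq0$, its second equation reads $\im\log(\pm w_2)=|z|^4/2$, so $M$ is of finite type there. For every $m\ge1$, the maps
\[
(z,w_1,w_2)\mapsto(m^{1/4}z,\ m^{1/2}w_1,\ \pm w_2^m)
\]
send $(M,0)$ into $M$, hence into $M'$. They have the same $(m-1)$-jet at $0$.
\end{exa}

\begin{exa}\label{flat}
In Theorem \ref{smooth}, smooth CR maps need not be determined even by their Taylor series. The function $\psi(w)=\exp(-(-iw)^{-1/2})$ is holomorphic for $\im w>0$, smooth for $\im w\ge0$, and flat at $0$. Extend it smoothly to $\C$. The hypersurface $M=\{\im w=|z|^2+|\psi(w)|^2\}$ is smooth and strictly pseudoconvex near $0$, and lies in $\{\im w\ge0\}$. The maps $(z,w)\mapsto(z,\pm\psi(w),w)$ are distinct smooth CR embeddings of $(M,0)$ into $\{\im w=|z_1|^2+|z_2|^2\}$ with the same Taylor series.
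\end{exa}

\end{document}
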